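\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bW}{{\bf W}}
\newcommand{\bF}{{\bf f}}
\newcommand{\tu}{\widetilde{\bf u}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\dv}{\operatorname{div}_y}

\begin{document}

\title[Collisions and jamming in Navier--Stokes flow]{Rigid particles in three-dimensional Navier--Stokes flow collide only by jamming}
\author{Claude}
\date{Autonomous unpublished manuscript}

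\begin{abstract}
We consider finitely many smooth rigid particles of arbitrary shape moving in a bounded container filled with a three-dimensional Navier--Stokes fluid, with no-slip conditions. We prove that a first collision can take place only at a jammed configuration, that is, one in which compressive contact forces and the pressures of enclosed pockets of fluid can balance one another. This holds for all finite-energy weak solutions. Consequently, in every smooth container and for almost every choice of the shapes, the particles never collide. Conversely, every nondegenerate jammed configuration with a direction of escape is reached in finite time under a force bounded in $L^2$. In particular, $n$ equal balls can collide inside a ball only for finitely many radii, and for $n\ge3$ such a radius exists. We also exhibit a collision between two spheroids with no external force.
\end{abstract}

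\maketitle

\section{Introduction}

\subsection{Formulation of the Moving Particle System}

This paper addresses the following question: when can the gap between rigid particles that move freely in a viscous incompressible fluid close in finite time?

Let $D\subset\R^3$ be a bounded container and let $D_1^0,\dots,D_n^0$ be bounded domains, the reference shapes of the particles. A \emph{configuration} is an $n$-tuple $q=(q_1,\dots,q_n)$ of orientation-preserving isometries. It places the $i$th particle at $D_i=q_i(D_i^0)$. We regard $D_0:=\R^3\setminus\overline D$ as a particle at rest. We write $\nu_i$ for the outer unit normal of $D_i$, and $\Omega(q):=D\setminus\bigcup_{i\ge1}\overline{D_i}$ for the fluid domain. Let $\Psi$ be the six-dimensional space of rigid velocity fields. A velocity of the configuration is an element $\xi=(\xi_1,\dots,\xi_n)$ of $\Psi^n$, and we always put $\xi_0=0$.

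The velocity $\bu$, the pressure $p$ and the configuration $q(t)$ satisfy
\begin{equation}\label{NS}
\begin{cases}
\partial_t\bu+\bu\cdot\nabla\bu=\mu\Delta\bu-\nabla p+\bF,\quad\nabla\cdot\bu=0,&\text{in }\Omega(q(t)),\\
\bu|_+=\bu|_-&\text{on }\partial D_i,\ 0\le i\le n,\\
\bu=\bu_i(t)\in\Psi,\quad\dot q_i=\bu_i\circ q_i,&\text{in }D_i,\ 1\le i\le n,\\
\bu=0&\text{in }D_0,
\end{cases}
\end{equation}
together with Newton's laws
\begin{equation}\label{Newton}
\int_{D_i}\rho_i\,(\partial_t\bu+\bu\cdot\nabla\bu-\bF)\cdot\boldsymbol\psi=\int_{\partial D_i}\boldsymbol\psi\cdot\sigma[\bu,p]\nu_i,\qquad\boldsymbol\psi\in\Psi,\quad1\le i\le n.
\end{equation}
Here $\mu>0$ is the viscosity, the constant $\rho_i>0$ is the density of the $i$th particle, $\bF$ is an external force, and $\sigma[\bu,p]=\mu(\nabla\bu+\nabla\bu^{\rm T})-p\,\mathbb I$.

Let $\rho$ be equal to $1$ in the fluid and to $\rho_i$ in $D_i$, and let $\|\cdot\|$ be the norm of $L^2(D)$. A \emph{weak solution on $[0,T)$} is a pair $(q,\bu)$ with the following properties. The closures of $D_0,\dots,D_n$ are disjoint for $t<T$. The field
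$$\bu\in L^\infty(0,T;L^2(D))\cap L^2(0,T;H^1_0(D))$$
is divergence free and satisfies the last two lines of \eqref{NS}. Finally,
\begin{equation}\label{weak}
\Big[\int\rho\bu\cdot\bv\Big]_s^t=\int_s^t\!\!\int\Big(\rho\bu\cdot(\partial_t\bv+\bu\cdot\nabla\bv)-\mu\nabla\bu:\nabla\bv+\rho\bF\cdot\bv\Big)
\end{equation}
for almost all $s<t<T$, including $s=0$, and every locally Lipschitz divergence-free $\bv$ that vanishes in $D_0$ and is rigid in each $D_i$. This is the usual notion of weak solution \cite{DE,Fe}, restricted to the times before the first contact. Since
\begin{equation}\label{qdot}
|\dot q|\le C\|\bu\|\le C\|\nabla\bu\|,
\end{equation}
the limit $q(T)$ exists when $T<\infty$.

\subsection{Motivation and Background}

When two particles are at a small distance $\varepsilon$, the stress between them is large. For stationary flows it was estimated by Ammari, Kang, Kim and Yu \cite{AKKY} for two discs in Stokes flow, by Li and Xu \cite{LX,LX2} for convex particles, and by Li and Zhang \cite{LZ} for the Navier--Stokes equations. A central step in \cite{LX2,LZ} is the bound $O(\varepsilon)$ for the normal relative velocity of two free particles. Li and Zhang name the dynamics of several particles as the problem that their estimates are meant to serve. In the dynamics $\varepsilon$ is an unknown, and the first thing to decide is whether it can vanish.

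The same question limits the Cauchy theory. Strong solutions can be continued only while the particles stay apart \cite{Ta}. Weak solutions exist globally \cite{SST,Fe}, but their construction does not say whether contact occurs. Starovoitov \cite{St} showed that the energy alone excludes very flat contacts, and that singular forces can produce collisions.

For regular forces the answer is known in particular geometries; see the survey \cite{Os}. In the plane, collisions were excluded for discs by Hesla \cite{He} and Hillairet \cite{Hi}, and for an ellipse in a wide channel by Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS}. G\'erard-Varet and Hillairet \cite{GH} showed that rough bodies can collide. In three dimensions, Hillairet and Takahashi \cite{HT1} proved that a ball cannot hit a plane wall, and Hillairet and Sabbagh \cite{HS} excluded collisions between balls in a Stokes fluid filling $\R^3$. On the other hand, Hillairet and Takahashi \cite{HT2} found a container in which a falling ball does touch the wall, while entering a hole of exactly its own width. Smoothness is therefore not enough in three dimensions. To our knowledge, the literature contains no criterion that separates these two behaviors for general shapes.

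We give such a criterion for any number of particles, with no convexity or symmetry assumption. The contacts may be degenerate and may fill curves. The criterion concerns only the statics of the limiting configuration. It shows that the absence of collisions is the generic situation, and that the example of \cite{HT2} is an instance of the only possible mechanism.

Several ideas come from earlier work. Testing the momentum equation with a lubrication field goes back to \cite{Hi}, and it was applied to several particles in \cite{HS}. The integral of the inverse gap was used for an elastic beam by Grandmont and Hillairet \cite{GrH}. Our auxiliary fields are modeled on those of \cite{LX2,LZ}, and Proposition \ref{propflat} is a variant of the argument of \cite{St}. Equilibrium stresses are classical in the theory of packings \cite{Co,BBK}.

\subsection{Assumptions on the Domains and Jammed Configurations}

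We assume that $\partial D,\partial D_1^0,\dots,\partial D_n^0$ are connected surfaces of class $C^\infty$. A configuration is \emph{admissible} if the open sets $D_0,\dots,D_n$ are pairwise disjoint. Its contact set is
$$\cC(q):=\bigcup_{0\le j<i\le n}\cC_{ij},\qquad\cC_{ij}:=\partial D_i\cap\partial D_j.$$
An admissible $q$ is \emph{contact-free} if $\cC(q)=\emptyset$. Exactly two particles meet at a contact point, with opposite normals, so the compact sets $\cC_{ij}$ are disjoint. At such a point the Hessian of the gap between the two surfaces is a nonnegative quadratic form on the common tangent plane. We call the contact \emph{flat} if this form is zero and \emph{nondegenerate} if it is positive definite. A velocity $\xi\in\Psi^n$ opens the contact $x\in\cC_{ij}$ at the rate
\begin{equation}\label{opening}
w_\xi(x):=(\xi_i(x)-\xi_j(x))\cdot\nu_j(x).
\end{equation}

\begin{definition}
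An admissible configuration $q$ is \emph{jammed} if there are a finite measure $\lambda\ge0$ on $\cC(q)$ and a bounded, locally constant function $P$ on $\Omega(q)$, with $\lambda\neq0$ or $P$ not constant, such that
\begin{equation}\label{jam}
\int_{\cC(q)}w_\xi\,d\lambda=\sum_{i=1}^n\int_{\partial D_i\setminus\cC(q)}P\,\xi_i\cdot\nu_i\qquad\text{for all }\xi\in\Psi^n.
\end{equation}
\end{definition}

Identity \eqref{jam} says that every particle is in equilibrium under the compressive normal forces $\lambda$ and the pressure $P$. The pressure matters only if the particles seal off a pocket of fluid. When $\cC(q)$ is finite and nonempty, $q$ is jammed exactly when no velocity opens all the contacts at once; see Lemma \ref{lemalt}. The simplest example is a chain of balls that spans a diameter of a spherical container.

\subsection{Absence of Collisions}

\begin{theorem}[Collision Criterion]\label{main}
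Let $(q,\bu)$ be a weak solution on $[0,T)$ with $T<\infty$ and $\bF\in L^1(0,T;L^2(D))$. If $q(T)$ has a contact point, then $q(T)$ is jammed and none of its contacts is flat. The same holds for $T=\infty$ if, in addition, $\int_0^\infty\|\nabla\bu\|\,dt<\infty$.
\end{theorem}

Jamming requires a coincidence between the shapes. To make this precise, write $D_i^0=\{g_i<0\}$, where $g_i$ is smooth and has $0$ as a regular value, and fix $\chi_i\in C_c^\infty(\R^3)$ equal to $1$ near $\partial D_i^0$. For a small $n$-tuple $\mathsf p=(\mathsf p_1,\dots,\mathsf p_n)$ of polynomials of degree at most $6n$, consider the perturbed shapes
\begin{equation}\label{perturb}
\{g_i+\chi_i\mathsf p_i<0\},\qquad1\le i\le n.
\end{equation}

\begin{theorem}[Generic Shapes Never Collide]\label{generic}
Let $D,D_1^0,\dots,D_n^0$ be arbitrary. For Lebesgue almost every small $\mathsf p$, the particles \eqref{perturb} have no jammed configuration in $D$. For these shapes no weak solution reaches a contact in finite time, whatever the viscosity, the densities, the contact-free initial data and the force $\bF\in L^1_{\rm loc}([0,\infty);L^2(D))$.
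\end{theorem}

\begin{remark}
$(i)$ No smallness and no energy inequality are assumed. For the shapes of Theorem \ref{generic}, a strong solution can break down only through a singularity of the fluid itself.

$(ii)$ Let $\bF=0$, and let the energy inequality hold between almost all pairs of times. Then the energy decays exponentially, so that $\int_0^\infty\|\nabla\bu\|\,dt<\infty$. For the shapes of Theorem \ref{generic}, all gaps then stay bounded below on $[0,\infty)$.
\end{remark}

\subsection{The Optimality of the Criterion}

Suppose that $\cC(q_*)=\{x_1,\dots,x_k\}$ consists of nondegenerate contacts. The least width $h_c(q)$ of the gap near $x_c$, counted negatively in case of overlap, is then a smooth function of $q$ near $q_*$, and $dh_c(\xi)=w_\xi(x_c)$ at $q_*$.

\begin{theorem}[Jamming Produces Collisions]\label{converse}
Assume in this situation that
\begin{itemize}
\item[(a)] the forms $dh_1,\dots,dh_k$ have rank $k-1$ at $q_*$, and $\sum_c\lambda_c\,dh_c=0$ there with all $\lambda_c>0$;
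\item[(b)] the Hessian of $\sum_c\lambda_ch_c$ at $q_*$ is positive in some direction of $\bigcap_c\ker dh_c$.
\end{itemize}
Then there are $T<\infty$, $\bF\in L^\infty(0,T;L^2(D))$ and a weak solution on $[0,T)$, smooth in the fluid for $t<T$, with $q(T)=q_*$.
\end{theorem}

Condition (a) says that $q_*$ is jammed in exactly one way and that all contacts carry load. Condition (b) provides a direction of escape. If the Hessian is instead negative definite on $\bigcap_c\ker dh_c$, then $q_*$ is isolated among the admissible configurations and cannot be approached at all. We do not prove a converse for other jammed configurations, such as those with pockets.

\begin{corollary}\label{balls}
For each $n$, there are only finitely many radii $r<1$ for which $n$ balls of radius $r$ can collide in finite time in the unit ball under a force in $L^1(0,T;L^2)$. If $n\ge3$, then $r=1/n$ is one of them.
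\end{corollary}

The last result needs no force. Let
\begin{equation}\label{spheroids}
D=\{x_1^2+\tfrac14(x_2^2+x_3^2)<1\},\qquad D_1^0=\{x_1^2+4(x_2^2+x_3^2)<1\},
\end{equation}
and call a solution \emph{symmetric} if it is invariant under $x\mapsto-x$ and under $x_3\mapsto-x_3$. The particle then rotates about the $x_3$-axis by an angle $\theta(t)$. It touches the wall exactly when $\theta\in\pi\mathbb Z$.

\begin{theorem}[An Unforced Collision]\label{unforced}
Let $\bF=0$ and let the shapes be \eqref{spheroids}. There are smooth symmetric contact-free initial data such that every symmetric weak solution satisfying the energy inequality collides at a finite time $T$. Moreover, $\frac12\le\dot\theta\le\frac32$ and $\|\nabla\bu(t)\|_{L^\infty}\ge c\,(T-t)^{-2}$ for almost every $t<T$.
\end{theorem}

Symmetric weak solutions are obtained by running the usual construction in the symmetric class, as in \cite{HT2}. The local strong solution is symmetric by uniqueness, so it breaks down in finite time.

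The paper is organized as follows. Section \ref{sec2} states the two main estimates and deduces Theorem \ref{main} from them. Section \ref{sec3} constructs auxiliary fields in the narrow regions, and Section \ref{sec4} proves the main estimates. Theorem \ref{generic} is proved in Section \ref{sec5}, and the results on collisions in Section \ref{sec6}.

\section{Proof Strategy of Theorem \ref{main} and the Main Ingredients}\label{sec2}

The energy rules out flat contacts. At the remaining contacts the gap $\delta$ has positive Laplacian. If the configuration is not jammed, we can test \eqref{weak} with a field that opens every gap at a positive rate $w$. The viscous term is then, up to errors suited to Gr\"onwall's inequality, the time derivative of $\int w/(\delta\,\Delta_y\delta)$. This integral is infinite at contact.

\subsection{Coordinates in the Narrow Regions}\label{coords}

Fix an admissible configuration $q_*$ with contacts. What follows is done for each pair $j<i$ such that $\cC_{ij}\ne\emptyset$ at $q_*$, and we omit these indices where possible. Constants are uniform for $q$ in a neighborhood of $q_*$, which we shrink when necessary.

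We work in the frame of $D_j$ and put $\nu=\nu_j$. To the point $y+s\nu(y)$, with $y\in\partial D_j$ and $s$ small, we assign the coordinates $(y,z)$, where $z=\int_0^sJ(y,s')\,ds'$ and $J=1+O(s)$ is the Jacobian of $(y,s)\mapsto y+s\nu(y)$. Then $dx=dy\,dz$, where $dy$ is the area measure. A vector field $\bv$ has components $(v',v^z)$, with $v'$ tangent to $\partial D_j$, and
\begin{equation}\label{calc}
\nabla\cdot\bv=\dv v'+\partial_zv^z,\quad\bv=(\mathbb I+zB_1)(v'+v^z\nu),\quad\nabla g=(\mathbb I+zB_2)(\nabla_yg+\nu\,\partial_zg)
\end{equation}
with smooth matrices $B_1,B_2$. Operators with the subscript $y$ act on the surface $\partial D_j$.

Over a neighborhood of the closure of a small neighborhood $\omega$ of $\cC_{ij}$, the surface $\partial D_i$ is a graph $z=\delta(y,q)$, with $\delta$ smooth in $(y,q)$. The \emph{narrow region} is
$$\cG:=\{y\in\omega,\ 0<z<\delta(y,q)\}.$$
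We have $\delta\ge0$ for admissible $q$. Outside any fixed neighborhood of $\cC_{ij}$ in $\omega$, $\delta$ is bounded below when $q$ is close to $q_*$. For $\xi\in\Psi^n$, let $(\xi',\xi^z)$ be the components of $\xi_i-\xi_j$ at the point $(y,\delta(y,q))$. The derivative of $\delta$ with respect to $q$ in the direction $\xi$ is
$$w_\xi(y,q):=\xi^z-\xi'\cdot\nabla_y\delta,$$
which extends \eqref{opening}.

For a weak solution with $q(t)$ near $q_*$, put $\tu=\bu-\bu_j$ and
$$U:=\widetilde u'|_{z=\delta},\qquad Q:=\int_0^\delta\widetilde u'\,dz.$$
The field $\tu$ is divergence free, vanishes at $z=0$ and equals $\bu_i-\bu_j$ at $z=\delta$. Integration in $z$ and Poincar\'e's inequality on the vertical segments give
\begin{equation}\label{mass}
\partial_t\delta+\dv Q=0,\qquad\int_\cG\frac{|\tu|^2}{\delta^2}+\int_\omega\Big(\frac{|Q|^2}{\delta^3}+\frac{|U|^2}{\delta}\Big)\,dy\le C\|\nabla\bu\|^2.
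\end{equation}
Note also that $U$ is smooth in $y$, with all derivatives bounded by $C|\dot q|$.

\subsection{Main Estimates}

\begin{prop}\label{propflat}
Under the assumptions of Theorem \ref{main}, $q(T)$ has no flat contact.
\end{prop}

\begin{prop}\label{propmult}
Let $q_*$ be admissible with $\cC(q_*)\neq\emptyset$. Assume that $q_*$ has no flat contact and is not jammed. Then for contact-free $q$ near $q_*$ there are a field $\bv(x,q)$ and a number $V(q)\ge0$, both locally Lipschitz, with the following properties.
\begin{itemize}
\item[(i)] $\bv(\cdot,q)$ is divergence free, vanishes in $D_0$, is rigid in each $D_i$, and $\|\bv(\cdot,q)\|\le C$.
\item[(ii)] $V(q)\to\infty$ as $q\to q_*$.
\item[(iii)] Along any weak solution, with $\bv=\bv(x,q(t))$ and $V=V(q(t))$, for almost every $t$,
\begin{align}
\Big|\int\nabla\bu:\nabla\bv+6\frac{dV}{dt}\Big|&\le C(1+V)\|\nabla\bu\|,\label{visc}\\
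\Big|\int\rho\bu\cdot(\partial_t\bv+\bu\cdot\nabla\bv)\Big|&\le C(1+V)\|\nabla\bu\|^2.\label{inert}
\end{align}
\end{itemize}
\end{prop}

\subsection{The Completion of the Proof of Theorem \ref{main}}

By Proposition \ref{propflat}, $q_*:=q(T)$ has no flat contact. Suppose that it has a contact and is not jammed. Choose $t_0<T$ so that $q(t)$ stays in the neighborhood of Proposition \ref{propmult} for $t\ge t_0$, and insert $\bv(x,q(t))$ in \eqref{weak}. The left-hand side is bounded, by (i). Hence (iii) gives
$$6\mu V(q(t))\le C+C\int_{t_0}^t(1+V)\big(\|\nabla\bu\|+\|\nabla\bu\|^2+\|\bF\|\big)\,ds.$$
The last factor is integrable on $(t_0,T)$. By Gr\"onwall's inequality $V(q(t))$ is bounded, which contradicts (ii). \qed

\section{Some Technical Results in the Narrow Regions}\label{sec3}

\subsection{Weighted Classes}

For admissible $q$, we say that a function $g$ on $\cG$ belongs to $S^m$ if
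$$|\nabla_y^k\partial_z^lg|\le C_{kl}\,\delta^{m-k/2-l}\qquad\text{for all }k,l\ge0,$$
uniformly in $q$. Recall that a nonnegative function $g$ with bounded second derivatives satisfies $|\nabla_yg|\le C\sqrt g$ on compact subsets. Hence $z,\delta\in S^1$ and $1/\delta\in S^{-1}$. A smooth function $g(y,q)$ belongs to $S^0$. It belongs to $S^{1/2}$ if $|g|\le C\sqrt\delta$. It belongs to $S^1$ if $|g|\le C\delta$, as one sees by considering $C\delta\pm g$. Orders add under multiplication, $\nabla_y$ lowers the order by $\frac12$, and $\partial_z$ lowers it by $1$. By \eqref{calc}, for $g\in S^m$,
\begin{equation}\label{rules}
\nabla g-\nu\,\partial_zg\in S^{m-1/2},\qquad\Delta g-\partial_z^2g\in S^{m-1},\qquad\nabla g-\nabla_yg\in S^{m+1/2}\ \text{ if }\partial_zg=0.
\end{equation}

\subsection{Auxiliary Fields}

By a \emph{flux} we mean a tangent field $F=F_\xi(y,q)$ on $\omega$, linear in $\xi$ and smooth in $(y,q)$, such that
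\begin{equation}\label{flux}
\dv F=-w_\xi,\qquad|F|\le C|\xi|\sqrt\delta\quad\text{for admissible }q.
\end{equation}
Given a flux, put $\varphi(s)=3s^2-2s^3$ and define a field $\bW$ in $\cG$ by
\begin{equation}\label{W}
M:=F-\frac\delta2\,\xi',\qquad\Theta:=\frac{z^2}{2\delta}\,\xi'+\varphi\Big(\frac z\delta\Big)M,\qquad W':=\partial_z\Theta,\qquad W^z:=-\dv\Theta.
\end{equation}
This field is divergence free and vanishes at $z=0$. At $z=\delta$ we have $\Theta=F$, $W'=\xi'$ and $W^z=-\dv F+\xi'\cdot\nabla_y\delta=\xi^z$. Thus $\xi_j+\bW$ matches the rigid velocities of both particles.

For $|\xi|\le1$ we have $\Theta\in S^{1/2}$, and its derivative in $q$ at fixed $(y,z)$ is in $S^{-1/2}$. Therefore
\begin{equation}\label{Wbound}
|\bW|\le C\delta^{-1/2},\qquad|\nabla\bW|+|\partial_q\bW|\le C\delta^{-3/2}.
\end{equation}
Here $\partial_q$ may be taken at a fixed point $x$ of space, since the motion of the frame adds only terms bounded by $C(|\bW|+|\nabla\bW|)$.

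\subsection{Extension to the Whole Fluid}

For a connected component $\Omega_k$ of $\Omega(q_*)$, put
$$\Phi_k(\xi):=\sum_{i=1}^n\int_{(\partial D_i\cap\partial\Omega_k)\setminus\cC(q_*)}\xi_i\cdot\nu_i.$$

\begin{lemma}\label{lemglue}
Assume that $\Omega(q_*)$ has finitely many components $\Omega_1,\dots,\Omega_K$, and that a flux is given for each narrow region. Then there are neighborhoods $\omega'\subset\omega$ of the sets $\cC_{ij}$ and linear forms $I_k(q,\cdot)$ on $\Psi^n$, smooth in $q$ near $q_*$, with $I_k(q_*,\cdot)=-\Phi_k$, such that the following holds. For contact-free $q$ and $\xi\in\Psi^n$ there is a Lipschitz field $\bv(\cdot\,;q,\xi)$, linear in $\xi$, such that
\begin{itemize}
\item[(i)] $\bv=\xi_i$ in $D_i$ for $0\le i\le n$, and $\bv=\xi_j+\bW$ in the narrow regions over $\omega'$;
\item[(ii)] in the rest of the fluid, $\bv$ is smooth in $(x,q)$ with uniformly bounded derivatives;
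\item[(iii)] $\nabla\cdot\bv=0$ if $I_k(q,\xi)=0$ for $2\le k\le K$.
\end{itemize}
\end{lemma}

\begin{proof}
At $q_*$, the sets $\overline{D_i}\setminus\cC(q_*)$ are disjoint and relatively closed in $\R^3\setminus\cC(q_*)$. Choose $\eta_i\in C^\infty(\R^3\setminus\cC(q_*))$ equal to $1$ near the $i$th of these sets and to $0$ near the others. Let $A_i$ be a polynomial field, linear in $\xi_i$, whose curl is $\xi_i$, and put
$$\bv^0:=\operatorname{curl}\sum_{i=1}^n\eta_iA_i.$$
Away from any fixed neighborhood of $\cC(q_*)$, this field is smooth and equals $\xi_i$ on $D_i$ for all $q$ close to $q_*$.

Take $\chi\in C_c^\infty(\omega)$ equal to $1$ near $\cC_{ij}$, and a smooth function $\beta$ equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Over the support of $\nabla_y\chi$ the field ${\bf Z}:=\xi_j+\bW-\bv^0$ is divergence free and vanishes at $z=0$ and $z=\delta$. Define $\bf Y$ by
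$$Y':=0,\qquad Y^z:=\int_0^z\nabla_y\chi\cdot Z'\,dz-m\,\beta\Big(\frac z\delta\Big),\qquad m(y):=\int_0^\delta\nabla_y\chi\cdot Z'\,dz.$$
It also vanishes at $z=0$ and $z=\delta$. Let $\bv^1$ be equal to $\xi_i$ in $D_i$, to $\chi(\xi_j+\bW)+(1-\chi)\bv^0-{\bf Y}$ in the narrow regions, and to $\bv^0$ in the rest of the fluid. The divergence of $\bv^1$ is
$$g:=\frac m\delta\,\beta'\Big(\frac z\delta\Big),$$
extended by zero. This function is smooth in $(x,q)$ and is supported in a fixed compact subset of $\Omega(q_*)$. Put $I_k(q,\xi):=\int_{\Omega_k}g$. For contact-free $q$ the field $\bv^1$ is Lipschitz and has compact support, so $\sum_kI_k=0$.

To compute $I_k$ at $q_*$, multiply $\bv^1$ by a cutoff which is a function of $\delta/\epsilon$ in the narrow regions, vanishes for $\delta<\epsilon$, and equals $1$ for $\delta>2\epsilon$ and outside these regions. Apply the divergence theorem in $\Omega_k$. On the set $\{\epsilon<\delta<2\epsilon\}$, both $|\bv^1|$ and the gradient of the cutoff are at most $C\epsilon^{-1/2}$, and the vertical segments have length at most $C\epsilon$. The term containing this gradient is thus bounded by $C$ times the area of $\{0<\delta<2\epsilon\}$, which tends to zero. Hence $I_k(q_*,\cdot)=-\Phi_k$.

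Finally, fix $\phi_k\in C_c^\infty(\Omega_k)$ with integral $1$, and a smooth connected domain compactly contained in $\Omega_k$ that contains the supports of $\phi_k$ and $g|_{\Omega_k}$. On such a domain, Bogovskii's operator is a linear right inverse of the divergence on functions of mean zero. It preserves $C_c^\infty$ and is bounded from $H^l_0$ to $H^{l+1}_0$ for every $l$; see \cite[Section III.3]{Ga}. Apply it to $g-I_k\phi_k$ for each $k$, and subtract the results from $\bv^1$. The resulting field $\bv$ has divergence $\sum_kI_k\phi_k$, and (i)--(iii) hold if $\omega'$ is small enough.
\end{proof}

\subsection{Opening All the Contacts}

\begin{lemma}\label{lemalt}
Let $q_*$ be admissible with $\cC(q_*)\neq\emptyset$.
\begin{itemize}
\item[(i)] If $q_*$ is not jammed, then $\Omega(q_*)$ has finitely many components $\Omega_1,\dots,\Omega_K$, the forms $\Phi_2,\dots,\Phi_K$ are linearly independent, and there is $\xi_*\in\Psi^n$ with $\Phi_k(\xi_*)=0$ for all $k$ and $w_{\xi_*}>0$ on $\cC(q_*)$.
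\item[(ii)] If $\cC(q_*)$ is finite, then $\Omega(q_*)$ is connected, and $q_*$ is jammed if and only if there is no $\xi$ with $w_\xi>0$ on $\cC(q_*)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A nontrivial finite linear relation among $\Phi_2,\Phi_3,\dots$ would give \eqref{jam} with $\lambda=0$ and a nonconstant $P$. So these forms are independent, and there are at most $6n$ of them. The convex hull of the forms $\xi\mapsto w_\xi(x)$, $x\in\cC(q_*)$, is compact. It does not meet the span of the $\Phi_k$, since a common point would give \eqref{jam} with a probability measure $\lambda$. Strict separation yields $\xi_*$.

(ii) Each set $\partial D_i\setminus\cC(q_*)$ is connected, so it borders a single component $\Omega_{k(i)}$. Every component arises in this way. If $D_i$ and $D_j$ touch, the narrow region around an isolated contact shows that $k(i)=k(j)$. The sets $\Omega_k\cup\bigcup_{k(i)=k}\overline{D_i}$ therefore form a finite partition of $\R^3$ into closed sets, and there is only one of them. Consequently $P$ is constant and the right-hand side of \eqref{jam} is zero. A jammed configuration then admits no $\xi$ with $w_\xi>0$, and the converse follows from (i).
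\end{proof}

\section{Proofs of the Main Estimates}\label{sec4}

\subsection{Proof of Proposition \ref{propflat}}

Let $q_*=q(T)$, and suppose that it has a flat contact. Take this point as the origin of local coordinates $y$ on $\partial D_j$. Since $\delta(\cdot,q_*)\ge0$ and its Hessian vanishes at $0$, its cubic Taylor term vanishes too. Thus $\delta(y,q_*)\le C|y|^4$.

Fix a nonzero function $\vartheta\ge0$ in $C_c^\infty(B_1)$, where $B_r$ is the disc $\{|y|<r\}$. For small $r$ and for $t$ close to $T$, put
$$m_r(t):=1+r^{-6}\int\vartheta(y/r)\,\delta(y,q(t))\,dy.$$
Then $m_r(T)\le C_0$, with $C_0$ independent of $r$. On $B_r$, the function $\delta\ge0$ differs from its cubic Taylor polynomial by at most $Cr^4$. Since all norms on cubic polynomials are equivalent,
\begin{equation}\label{supdelta}
\sup_{B_r}\delta(\cdot,q(t))\le Cr^4m_r(t).
\end{equation}
By \eqref{mass} and the Cauchy--Schwarz inequality,
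$$|\dot m_r|\le Cr^{-7}\int_{B_r}|Q|\,dy\le Cr^{-6}\Big(\sup_{B_r}\delta\Big)^{3/2}\|\nabla\bu\|\le Cm_r^{3/2}\|\nabla\bu\|.$$
Therefore
$$m_r(t)^{-1/2}\ge C_0^{-1/2}-C\int_t^T\|\nabla\bu\|\,ds.$$
It follows that $m_r(t)\le4C_0$ for some $t<T$ that does not depend on $r$. Letting $r\to0$ in \eqref{supdelta}, we find $\delta(0,q(t))=0$. This is impossible, because $q(t)$ is contact-free. \qed

\subsection{Proof of Proposition \ref{propmult}}

\emph{Step 1. The flux.} No contact is flat, so after shrinking $\omega$ we have $\Delta_y\delta\ge c>0$ on $\omega$. Put
$$a:=\frac{w_\xi}{\Delta_y\delta},\qquad g:=\nabla_ya\cdot\nabla_y\delta.$$
Then $\dv(-a\nabla_y\delta)=-w_\xi-g$, and $|g|\le C|\xi|\sqrt\delta$ for admissible $q$. We shall solve $\dv F^1=g$ with $|F^1|\le C|\xi|\delta$.

Each contact point is the center of a coordinate rectangle $\{|y_1|<r,\ |y_2|<r'\}$ in which $\partial_1^2\delta\ge c>0$, and in which $\partial_1\delta$ vanishes exactly on a smooth graph $y_1=\phi(y_2,q)$ with $|\phi|<r/2$. Along each line on which $y_2$ is constant, $\delta$ increases away from this graph. For admissible $q$ we also have
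$$\delta\ge\tfrac c2\,|y_1-\phi|^2.$$
Cover $\cC_{ij}$ by finitely many such rectangles, and take subordinate cutoffs $\chi_\alpha$ whose sum is $1$ near $\cC_{ij}$. In the rectangle with index $\alpha$, let $\jmath$ be the area density and let $\vartheta\in C_c^\infty(-r,r)$ be equal to $1$ for $|y_1|\le2r/3$. Define
$$F^1_\alpha:=\frac{\vartheta(y_1)}{\jmath}\Big(\int_{\phi(y_2,q)}^{y_1}\jmath\,\chi_\alpha g\,dy_1\Big)\,\partial_1.$$
This field is smooth in $(y,q)$ and has compact support in the rectangle. The contact points of the rectangle lie on the graph, so $\dv F^1_\alpha=\chi_\alpha g$ near $\cC_{ij}$. The monotonicity of $\delta$ gives
$$|F^1_\alpha|\le C|\xi|\sqrt\delta\,|y_1-\phi|\le C|\xi|\delta.$$
After shrinking $\omega$ once more, $F:=-a\nabla_y\delta+\sum_\alpha F^1_\alpha$ is a flux in the sense of \eqref{flux}. For $|\xi|\le C$, the field $M$ in \eqref{W} satisfies
\begin{equation}\label{Mmain}
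M+a\nabla_y\delta\in S^1.
\end{equation}

\emph{Step 2. The field $\bv$ and the function $V$.} Apply Lemma \ref{lemalt}(i) and Lemma \ref{lemglue}. The forms $I_k(q,\cdot)$, $2\le k\le K$, are independent at $q_*$ and vanish there on $\xi_*$. Hence there is a smooth function $\xi(q)$ with $\xi(q_*)=\xi_*$ and $I_k(q,\xi(q))=0$ for $2\le k\le K$. From now on $\xi=\xi(q)$ and
$$\bv(x,q):=\bv(x;q,\xi(q)).$$
The vertical segments of $\cG$ have length comparable to $\delta$. So (i) follows from Lemma \ref{lemglue} and \eqref{Wbound}.

Since $w_{\xi_*}>0$ on $\cC(q_*)$, we may shrink $\omega'$ so that $a\ge c>0$ on it. Take $\chi_1\in C_c^\infty(\omega')$ with $0\le\chi_1\le1$ and $\chi_1=1$ near $\cC_{ij}$. Put
$$\alpha:=\chi_1a,\qquad V(q):=\sum\int_\omega\frac{\alpha}{\delta}\,dy,$$
where the sum runs over the narrow regions. Near a contact point $y_*$ we have $\delta(y,q_*)\le C|y-y_*|^2$, so Fatou's lemma gives (ii). Moreover,
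\begin{equation}\label{V0}
\int_\omega\frac{dy}{\delta}\le C(1+V).
\end{equation}

\emph{Step 3. The viscous term.} We write $\approx$ for equality up to an error bounded by $C(1+V)\|\nabla\bu\|$. Outside the parts of the narrow regions where $\chi_1=1$, the gradient of $\bv$ is bounded. By \eqref{W}, \eqref{Mmain} and \eqref{rules},
$$\nabla\bW+\frac a{\delta^2}\,\varphi''\Big(\frac z\delta\Big)\,\nabla_y\delta\otimes\nu\in S^{-1}.$$
The contribution of $S^{-1}$ is an admissible error, because \eqref{V0} gives
$$\int_\cG\frac{|\nabla\bu|}{\delta}\le C(1+V)^{1/2}\|\nabla\bu\|.$$
By \eqref{calc}, the tangential part of $\partial_\nu\bu$ equals $\partial_z\widetilde u'+O(|\dot q|+|\tu|+\delta|\nabla\bu|)$. This remainder is multiplied by a factor $O(\delta^{-3/2})$, and its integral over $\cG$ is also an admissible error, by \eqref{qdot}, \eqref{mass} and \eqref{V0}. Since $\varphi''(s)=6-12s$, an integration by parts gives
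$$\int_0^\delta\frac1{\delta^2}\,\varphi''\Big(\frac z\delta\Big)\,\partial_z\widetilde u'\,dz=\frac{12}{\delta^3}N,\qquad N:=Q-\frac\delta2\,U.$$
Consequently,
\begin{equation}\label{mainterm}
\int\nabla\bu:\nabla\bv\approx\sum6\int_\omega\alpha\,\nabla_y(\delta^{-2})\cdot N\,dy.
\end{equation}
We integrate by parts in $y$ and use $\dv Q=-\partial_t\delta$:
$$\int_\omega\alpha\,\nabla_y(\delta^{-2})\cdot N=-\int_\omega\frac{\nabla_y\alpha\cdot N}{\delta^2}+\int_\omega\frac{\alpha\,\partial_t\delta}{\delta^2}+\frac12\int_\omega\frac{\alpha\dv(\delta U)}{\delta^2}.$$
The first term on the right is at most $C(1+V)^{1/2}\|\nabla\bu\|$, by \eqref{mass} and \eqref{V0}. The other two are
$$-\frac d{dt}\int_\omega\frac\alpha\delta+\int_\omega\frac{\partial_t\alpha}\delta\qquad\text{and}\qquad\frac12\int_\omega\frac{\alpha\dv U+\dv(\alpha U)}{\delta}.$$
The numerators $\partial_t\alpha$ and $\alpha\dv U+\dv(\alpha U)$ are bounded by $C|\dot q|$. So \eqref{mainterm}, \eqref{V0} and \eqref{qdot} prove \eqref{visc}.

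\emph{Step 4. The inertial term.} In the narrow regions, \eqref{Wbound} gives
$$|\partial_t\bv+\bu\cdot\nabla\bv|\le C(|\dot q|+|\bu|)\,\delta^{-3/2},\qquad|\bu|\le C|\dot q|+|\tu|.$$
Elsewhere the first bound holds without the factor $\delta^{-3/2}$. The left-hand side of \eqref{inert} is therefore at most
$$C\|\bu\|^2+C\sum\Big(|\dot q|^2\int_\omega\frac{dy}{\delta^{1/2}}+\int_\cG\frac{|\tu|^2}{\delta^{3/2}}\Big)\le C(1+V)\|\nabla\bu\|^2,$$
by \eqref{qdot}, \eqref{mass} and \eqref{V0}. \qed

\section{Proof of Theorem \ref{generic}: Generic Shapes}\label{sec5}

Write $D_0=\{g_0<0\}$, where $g_0$ is smooth and has $0$ as a regular value. Put $q_0=\mathrm{id}$, $g_0^{\mathsf p}=g_0$ and $g_i^{\mathsf p}=g_i+\chi_i\mathsf p_i$ for $i\ge1$. For small $\mathsf p$, the zero set of $g_i^{\mathsf p}$ is a smooth connected surface on which $\chi_i=1$.

Fix $k\le6n+1$ and pairs of indices $j_c<i_c$, $1\le c\le k$. For a configuration $q$ and distinct points $x_1,\dots,x_k$, define
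$$G(q,x,\mathsf p):=\Big(g^{\mathsf p}_{i_c}\big(q_{i_c}^{-1}x_c\big),\ g^{\mathsf p}_{j_c}\big(q_{j_c}^{-1}x_c\big)\Big)_{1\le c\le k}\in\R^{2k}.$$
The differential of $G$ is onto at every zero. Indeed, the components that involve $g_0$ can be varied freely by moving the corresponding points $x_c$. The other components can then be varied freely by changing $\mathsf p$, because a polynomial of degree $6n$ can take arbitrary values at $6n+1$ distinct points.

We use the parametric transversality theorem \cite[Chapter 2]{GP}: if $0$ is a regular value of a smooth map that depends on a finite-dimensional parameter, then it is a regular value of the map with frozen parameter, for almost every value of the parameter. Hence, for almost every $\mathsf p$, zero is a regular value of $G(\cdot,\cdot,\mathsf p)$ for all of the finitely many choices of $k$ and of the indices. Fix such a $\mathsf p$.

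Let $q$ be admissible and let $x_1,\dots,x_k$ be distinct contact points, with $k\le6n+1$ and $x_c\in\cC_{i_cj_c}$. In the direction $(\xi,\dot x)$, the derivatives of the two components of $G$ with index $c$ are positive multiples of
$$\nu_{i_c}\cdot(\dot x_c-\xi_{i_c})\qquad\text{and}\qquad\nu_{j_c}\cdot(\dot x_c-\xi_{j_c}).$$
The normals are opposite, so the sum of these two expressions is $w_\xi(x_c)$. Since the differential is onto, the map
$$\Psi^n\ni\xi\longmapsto\big(w_\xi(x_c)\big)_{1\le c\le k}\in\R^k$$
is onto. This is impossible for $k=6n+1$. Hence $q$ has at most $6n$ contacts, and some $\xi$ opens all of them. By Lemma \ref{lemalt}(ii), $q$ is not jammed. A contact-free configuration has a connected fluid domain and is not jammed either. The second assertion of the theorem now follows from Theorem \ref{main}. \qed

\section{Proofs of Theorems \ref{converse} and \ref{unforced}: Collisions}\label{sec6}

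\subsection{Proof of Theorem \ref{converse}}

We choose a path along which the singular lubrication forces cancel, and we accompany it by an accurate approximate flow. The residual is the force $\bF$.

Near each contact, $\delta(\cdot,q)$ has a unique minimum point $y_c(q)$, which is smooth in $q$. We take $h_c(q):=\delta(y_c(q),q)$. This differs from the Euclidean width by $O(h_c^2)$, which does not affect (a) and (b). For admissible $q$, $\delta$ is comparable to $h_c+|y-y_c|^2$. Put
$$\gamma_c(q):=\frac{12\pi\mu}{\Delta_y\delta\,\sqrt{\det\nabla_y^2\delta}}\bigg|_{y=y_c(q)}.$$
This is the classical lubrication coefficient \cite{Cox}; it will reappear in Step 4.

\emph{Step 1. The path.} Choose exponents $m_c$ with $\min_cm_c=2$ such that the vector $(m_c\gamma_c(q_*))_c$ is proportional to $(\lambda_c)_c$. By (a) and (b), there is a $k$-dimensional submanifold through $q_*$ with coordinates $(h_1,\dots,h_{k-1},\ell)$, vanishing at $q_*$, on which $H:=\sum_c\lambda_ch_c$ satisfies $dH(0)=0$ and $\partial_\ell^2H(0)=2\kappa_0>0$. The function
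$$(s,\varrho,\varsigma)\longmapsto s^{-2}H(s^2\varrho_1,\dots,s^2\varrho_{k-1},s\varsigma)$$
extends smoothly to $s=0$, where it equals $\kappa_0\varsigma^2$. We set it equal to $\sum_{c=1}^k\lambda_c\varrho_c$ and solve for $\varsigma=\varsigma(s,\varrho)>0$ by the implicit function theorem. This is possible near $s=0$ and $\varrho=\lim_{s\to0}(s^{m_c-2})_c$, where the sum is positive.

Taking $\varrho_c=s^{m_c-2}$, we obtain for small $s>0$ a smooth curve of contact-free configurations on which $h_c=s^{m_c}$ for all $c$. It tends to $q_*$ as $s\to0$. Its first derivative is bounded and its second derivative is $O(1/s)$.

Put $\tau=T-t$ and $s=\tau^2$, with $T$ small. The resulting path $q(t)$ has a velocity $\xi(t)\in\Psi^n$ with
\begin{equation}\label{path}
|\xi|\le C\tau,\qquad|\dot\xi|\le C,\qquad|\dot h_c|\le C\tau\sqrt{h_c},\qquad|\log h_c|\le C|\log\tau|.
\end{equation}
The form $\sum_cm_c\gamma_c\,dh_c$ vanishes at $q_*$, and $q(t)$ is within $Cs$ of $q_*$. Therefore
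\begin{equation}\label{cancel}
\Big|\sum_c\gamma_c(q)\frac{\dot h_c}{h_c}\,dh_c\Big|=\frac{|\dot s|}{s}\Big|\sum_cm_c\gamma_c(q)\,dh_c\Big|\le C\tau.
\end{equation}

\emph{Step 2. The flux.} Fix a contact and use geodesic normal coordinates $y$ centered at $y_c(q)$ and depending smoothly on $q$. Put
$$\cL b:=\dv(\delta\nabla_yb-2b\nabla_y\delta),\qquad g_\xi:=w_\xi+\tfrac12\dv(\delta\xi').$$
At $q_*$ we may assume that $\delta=\kappa_1y_1^2+\kappa_2y_2^2+O(|y|^3)$ with $\kappa_1,\kappa_2>0$. With $\kappa=\kappa_1+\kappa_2$ we then have, up to terms of higher degree,
\begin{gather*}
\cL1=-4\kappa,\qquad\cL y_l=-(4\kappa+2\kappa_l)y_l,\qquad\cL(y_1y_2)=-6\kappa y_1y_2,\\
\cL y_l^2=-(4\kappa+4\kappa_l)y_l^2+2(\kappa_1y_1^2+\kappa_2y_2^2).
\end{gather*}
The block acting on $y_1^2,y_2^2$ has determinant $(4\kappa+2\kappa_1)(4\kappa+2\kappa_2)-4\kappa_1\kappa_2>0$. So the map that sends a polynomial $b$ of degree at most two to the second-order Taylor polynomial of $\cL b$ is invertible at $q_*$, and hence nearby.

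We obtain such a polynomial $b$, linear in $\xi$ and smooth in $q$, with $\cL b-g_\xi=O(|\xi||y|^3)$. Integrating in $y_1$ from $0$, we find a smooth field $M^1=O(|\xi||y|^4)$ with $\dv M^1=\cL b-g_\xi$. Put
\begin{equation}\label{Mconv}
M:=2b\nabla_y\delta-\delta\nabla_yb+M^1,\qquad F:=M+\frac\delta2\,\xi'.
\end{equation}
Then $F$ is a flux. Evaluating $\cL b=g_\xi$ at $y_c$, we find along the path
\begin{equation}\label{b0}
b(y_c)=-\frac{\dot h_c}{2\Delta_y\delta(y_c)}+O(\tau h_c).
\end{equation}

\emph{Step 3. The force in the fluid.} By Lemma \ref{lemalt}(ii), $\Omega(q_*)$ is connected. So the field
$$\bu(t):=\bv(\cdot\,;q(t),\xi(t))$$
given by Lemma \ref{lemglue} is divergence free. Take $\chi_1\in C_c^\infty(\omega')$ equal to $1$ near the contact. In the narrow regions let
$$p:=\mu\chi_1(\overline p+\partial_zW^z),\qquad\overline p:=\frac{12b}{\delta^2},$$
and let $p=0$ elsewhere. Define $\bF$ in the fluid by the first equation of \eqref{NS}. It is bounded outside the parts of the narrow regions where $\chi_1=1$.

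By \eqref{path} and \eqref{b0}, both $b$ and $\partial_t\delta=w_\xi$ belong to $\tau S^{1/2}$. It follows that
$$M,\Theta\in\tau S^1,\qquad M^1\in\tau S^2,\qquad W'\in\tau S^0,\qquad W^z\in\tau S^{1/2},\qquad\overline p\in\tau S^{-3/2}.$$
Since $\varphi'''=-12$, formulas \eqref{W} and \eqref{Mconv} give
$$\partial_z^2W'=-\frac{12M}{\delta^3}=\nabla_y\overline p-\frac{12M^1}{\delta^3}.$$
By \eqref{calc} and \eqref{rules}, the following identities hold modulo $\tau S^{-1}$:
$$\Delta\bW=\partial_z^2W'+\nu\,\partial_z^2W^z,\qquad\nabla\overline p=\nabla_y\overline p,\qquad\nabla\partial_zW^z=\nu\,\partial_z^2W^z.$$
Hence $\mu\Delta\bu-\nabla p\in\tau S^{-1}$. We also have $|\bu|\le C\tau$ and $|\nabla\bu|\le C\tau/\delta$.

Next we differentiate \eqref{Mconv} and \eqref{W} in time at fixed $(y,z)$. The function $\partial_tb$ is smooth with bounded derivatives, and $\partial_tM^1$ vanishes to third order at $y_c$. Together with $b,\partial_t\delta\in\tau S^{1/2}$, this gives $\partial_tM,\partial_t\Theta\in S^{1/2}$. So the time derivative of $\bW$ in the frame of $D_j$ belongs to $S^{-1/2}$. The motion of the frame and the convective term contribute $O(\tau^2/\delta)$. Altogether,
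$$|\bF|\le C\big(\delta^{-1/2}+\tau\delta^{-1}\big)\quad\text{in }\cG.$$
Since $\int_\cG\delta^{-2}=\int_\omega\delta^{-1}dy\le C|\log\tau|$, both $\bF$ and $\nabla\bu$ are bounded in $L^2$ of the fluid domain, uniformly in time.

\emph{Step 4. The forces on the particles.} For $\eta\in\Psi^n$ with $|\eta|\le1$, put
$$\mathcal F(\eta):=\sum_{i=1}^n\int_{\partial D_i}\eta_i\cdot\sigma[\bu,p]\nu_i.$$
In the narrow regions $\sigma[\bu,p]=-\mu\chi_1\overline p\,\mathbb I+O(\tau/\delta)$, and elsewhere $\sigma[\bu,p]=O(\tau)$. Adding the contributions of the surfaces $z=0$ and $z=\delta$, we obtain
$$\mathcal F(\eta)=12\mu\sum_c\int_\omega\frac{\chi_1b\,\widehat w}{\delta^2}\,dy+O(\tau|\log\tau|),\qquad\widehat w:=\big(\eta_i^z-\eta_i'\cdot\nabla_y\delta\big)\big|_{z=\delta}-\eta_j^z\big|_{z=0}.$$
The function $\widehat w$ is smooth, and $\widehat w(y_c)=dh_c(\eta)+O(h_c)$.

By the Morse lemma with parameters, there are coordinates $\hat y$ in which $\delta=h_c+|\hat y|^2$. Expand a function $\phi\in C_c^2(\omega)$, multiplied by the area density, to first order in $\hat y$. The linear term integrates to zero over discs, so
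$$\int_\omega\frac{\phi}{\delta^2}\,dy=\frac{2\pi\,\phi(y_c)}{h_c\sqrt{\det\nabla_y^2\delta(y_c)}}+O\big(\|\phi\|_{C^2}|\log h_c|\big).$$
We apply this to $\phi=\chi_1b\,\widehat w$, whose $C^2$ norm is $O(\tau)$. By \eqref{b0} and \eqref{cancel},
$$\mathcal F(\eta)=-\sum_c\gamma_c(q)\frac{\dot h_c}{h_c}\,dh_c(\eta)+O(\tau|\log\tau|)=O(\tau|\log\tau|).$$
Define $\bF$ in each $D_i$ as the rigid field for which \eqref{Newton} holds. It is bounded, because $\mathcal F$, $\xi$ and $\dot\xi$ are. Thus $(q,\bu,p)$ is a classical solution for $t<T$, it has finite energy, and $q(T)=q_*$. \qed

\subsection{Proof of Corollary \ref{balls}}

There are finitely many contacts and they are nondegenerate. In terms of the centers $x_i$, the gaps $h_c$ are the functions $|x_i-x_j|-2r$ and $1-r-|x_i|$. By Lemma \ref{lemalt}(ii), a configuration is jammed exactly when there are weights $\lambda_c$ with
$$\lambda_c\ge0,\qquad\sum_c\lambda_c=1,\qquad\lambda_ch_c=0,\qquad\sum_c\lambda_c\,d_xh_c=0.$$
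The admissible triples $(r,x,\lambda)$ with these properties form a semialgebraic set. It is therefore a finite union of connected smooth manifolds \cite[Chapter 2]{BCR}, and we may assume that the support of $\lambda$ is constant on each of them. On such a manifold,
$$0=\sum_c\lambda_c\,dh_c=\Big(\sum_c\lambda_c\,\partial_rh_c\Big)dr.$$
Since $\partial_rh_c<0$, the radius is constant there. Thus jammed configurations exist for only finitely many $r$ (compare \cite{BBK}), and Theorem \ref{main} gives the first assertion.

For $r=1/n$, place the balls along a diameter. The $n+1$ forms $dh_c$ have rank $n$ and their sum is zero, so (a) holds. If $n\ge3$, move a ball that does not touch the wall perpendicularly to the diameter. This opens two gaps to second order and leaves the others unchanged, so (b) holds. Theorem \ref{converse} now applies. \qed

\subsection{Proof of Theorem \ref{unforced}}

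Let $0<|\theta|\le\frac12$, and let $\hat x_2=x_2\cos\theta-x_1\sin\theta$. The fluid is the set where both functions
$$g_0:=1-|x|^2+\tfrac34(x_2^2+x_3^2),\qquad g_1:=|x|^2-1+3(\hat x_2^2+x_3^2)$$
are positive. Their sum is
$$d:=\tfrac34x_2^2+3\hat x_2^2+\tfrac{15}4x_3^2.$$
In the fluid, $d$ is comparable to $\theta^2+x_2^2+x_3^2$, and $|\partial_\theta d|\le C\sqrt d$. Where $d$ is small, the fluid segments parallel to the $x_1$-axis have length at most $Cd$.

The function $\psi:=\frac12(x_1^2+x_2^2-1)$ satisfies $|\psi|\le Cd$ in the fluid. With $\beta$ as in the proof of Lemma \ref{lemglue}, define
$$\bv(x,\theta):=(-\partial_2,\partial_1,0)\big(\psi\,\beta(g_0/d)\big)$$
in the fluid, and $\bv:=(-x_2,x_1,0)$ in the particle. This field is smooth, symmetric and divergence free, and it vanishes near $\partial D$. In the fluid,
$$|\bv|\le C,\qquad|\nabla\bv|\le Cd^{-1},\qquad|\partial_\theta\bv|\le Cd^{-1/2}.$$
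Since $d\ge g_0$, Hardy's inequality bounds the $L^2$ norm of $\bu/d$ in the fluid by $C\|\nabla\bu\|$. Hence
\begin{equation}\label{spin}
\|\bv\|+\|\partial_\theta\bv\|\le C,\qquad\|\nabla\bv\|^2\le C\big|\log|\theta|\big|,\qquad\int|\bu|^2|\nabla\bv|\le C\|\bu\|\,\|\nabla\bu\|.
\end{equation}

Take $\theta(0)=-\theta_0$ with $\theta_0>0$ small, and $\bu(0)=\bv(\cdot,-\theta_0)$. Put $E:=\int\rho|\bu(0)|^2$, which is bounded independently of $\theta_0$. The energy inequality reads
$$\int\rho|\bu(t)|^2+2\mu\int_0^t\|\nabla\bu\|^2\,ds\le E.$$
In particular $|\dot\theta|\le C$, so that $|\theta(t)|\le\frac12$ for $t\le3\theta_0$. For such $t$ before the first contact, put
$$\Lambda(t):=\int_0^t\big|\log|\theta(s)|\big|\,ds.$$
We insert $\bv(x,\theta(t))$ in \eqref{weak}. By \eqref{spin} and the Cauchy--Schwarz inequality,
$$\Big|\int\rho\bu\cdot\bv-E\Big|\le C\big(\sqrt t+\sqrt{\Lambda(t)}\big).$$
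Also $|\int\rho|\bv|^2-E|\le Ct$, because the integral of $|\bv|^2$ over the particle does not depend on $\theta$. In the particle, $\bu-\bv=(\dot\theta-1)(-x_2,x_1,0)$. Expanding the square, we obtain for almost every $t$
\begin{equation}\label{boot}
|\dot\theta(t)-1|^2\le C\int\rho|\bu-\bv|^2\le C_1\big(\sqrt t+\sqrt{\Lambda(t)}\big),
\end{equation}
with $C_1$ independent of $\theta_0$.

Let $T\le3\theta_0$ be the supremum of the times up to which there is no contact and the right-hand side of \eqref{boot} is less than $\frac14$. On $(0,T)$ we have $\frac12\le\dot\theta\le\frac32$ almost everywhere. Therefore $T\le2\theta_0$ and
$$\Lambda(T)\le2\int_0^{\theta_0}|\log s|\,ds.$$
If $\theta_0$ is small, the right-hand side of \eqref{boot} is less than $\frac18$ at time $T$. So $T$ is a time of contact.

Finally, the tips of the particle have speed at least $\frac12$, and their distance to the wall is at most $C\theta^2\le C(T-t)^2$. This gives the lower bound for $\|\nabla\bu(t)\|_{L^\infty}$. \qed

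\end{document}
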